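\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\res}{res}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\lb}{\lambda}
\newcommand{\ze}{\zeta}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
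\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\begin{center}
{\Large\bf Large gap asymptotics for the confluent hypergeometric kernel\\[2pt] on an arbitrary finite union of intervals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip
\noindent{\bf Abstract.}
We find the large gap asymptotics, including the constant factor, of the confluent hypergeometric kernel determinant on any finite union of intervals. The Fisher--Hartwig singularity may lie inside the gap, at its edge, or outside it, and the parameters may be complex. For the sine kernel, this proves a formula conjectured by Fahs and Krasovsky.

\section{Introduction}
Write $\al_\pm=\al\pm\bt$, and call $(\al,\bt)\in\C^2$ {\it admissible} if $\Re\al>-1/2$ and $\al_\pm\ne-1,-2,\dots$. The confluent hypergeometric kernel is
\[
K^{(\al,\bt)}(x,y)=\frac{w(x)^{1/2}w(y)^{1/2}}{2\pi i}\,\frac{A(x)B(y)-A(y)B(x)}{x-y},\qquad w(z)=(-2iz)^{\al_+}(2iz)^{\al_-},
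\]
\[
A(z)=\frac{\Gamma(1+\al_+)}{\Gamma(1+2\al)}e^{-iz}\phi(1+\al_+,1+2\al,2iz),\quad
B(z)=\frac{\Gamma(1+\al_-)}{\Gamma(1+2\al)}e^{iz}\phi(1+\al_-,1+2\al,-2iz).
\]
Here $\phi$ is Kummer's function and the branches are principal, so that $w(x)=|2x|^{2\al}e^{-i\pi\bt\sgn x}$ on $\R$. Let $\Si$ be a union of bounded intervals $\Si_j=(a_j,b_j)$, $j=0,\dots,g$, with disjoint closures. We study
\[
F(s)=\det(I-K^{(\al,\bt)})_{L^2(s\Si)},\qquad s\to+\infty .
\]
For $\al,i\bt\in\R$, the kernel defines the point process of the Hua--Pickrell measures \cite{BO}, which also describes the eigenvalues of unitary ensembles near a Fisher--Hartwig singularity. Then $F(s)$ is the probability that $s\Si$ contains no points. For $\al=\bt=0$ the kernel is the sine kernel.

For $\Si=(-1,1)$, Deift, Krasovsky and Vasilevska \cite[Theorem 1]{DKV} proved that, locally uniformly in the admissible parameters,
\begin{equation}\label{DKV}
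F(s)=\frac{C_{\rm W}\,G(1+2\al)}{2^{2\al^2}G(1+\al_+)G(1+\al_-)}\,s^{\bt^2-\al^2-1/4}e^{-s^2/2+2\al s}\big(1+O(1/s)\big).
\end{equation}
Here $G$ is Barnes' function and $C_{\rm W}=2^{1/12}e^{3\ze'(-1)}$ is the Widom--Dyson constant \cite{K,E,DIKZ}. Another approach to \eqref{DKV} is given in \cite{XZ}.

Less is known for several intervals. For the sine kernel, after the work of Widom \cite{W}, Deift, Its and Zhou \cite{DIZ} described the oscillations of $F$ by a $\theta$-function. Their coefficient of $\ln s$ is a time average, their error $O(1/s)$ requires a Diophantine condition, and their constant is undetermined. Fahs and Krasovsky \cite{FK} found the coefficient and the constant for two intervals, and conjectured a formula for any number of intervals. Xu, Zhang and Zhao \cite{XZZ} extended the results of \cite{DIZ} to $\al,i\bt\in\R$ and $0\in\Si$. They left open the constant for $g\ge1$ and the value of the coefficient of $\ln s$ for $g\ge2$. For related results on the Bessel kernel and on multi-cut Hankel determinants, see \cite{BCL,CFWW}.

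We obtain the analogue of \eqref{DKV} for every $\Si$ and all admissible parameters. There are three cases:
\[
{\rm (I)}\ \ 0\in\Si,\qquad {\rm (II)}\ \ 0\in\pa\Si,\qquad {\rm (III)}\ \ 0\notin\overline\Si .
\]
The intervals may be numbered in any order, except that $0\in\overline{\Si}_0$ in cases I and II.

We first introduce the quantities which depend only on $\Si$. Let $p(z)=\prod_j(z-a_j)(z-b_j)$, and let $\sqrt{p(z)}\sim z^{g+1}$ be analytic outside $\overline\Si$. Boundary values from the half-planes $\C_\pm$ carry the subscripts $\pm$. Let $q$ be the monic polynomial of degree $g+1$ with $\int_{\Si_j}q/\sqrt{|p|}=0$ for all $j$. Define $\Om$, $\gamma$ and $c_v$ by
\[
\Om(z)=\int_{b_0}^z\frac{q(x)\,dx}{\sqrt{p(x)}},\qquad \Om'(z)=1+\frac{\gamma}{z^2}+O(z^{-3}),\qquad c_v=\frac{q(v)^2}{p'(v)},\quad v\in\pa\Si .
\]
For $1\le j\le g$, let $\mu_j$ be the real function on $\Si$ of the form (polynomial of degree $<g$)$/\sqrt p_+$ whose integral is $1$ over $\Si_j$, $-1$ over $\Si_0$, and $0$ over the other intervals. Set
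\[
V_j=\frac1\pi\int_\Si x\mu_j(x)dx,\quad \tau_{jk}=\frac1{\pi i}\iint_{\Si^2}\ln|x-y|\,\mu_j(x)\mu_k(y)dxdy,\quad
\theta(u)=\sum_{k\in\Z^g}e^{i\pi k\cdot\tau k+2\pi ik\cdot u}.
\]
Thus $\tau$ is the purely imaginary period matrix of the Riemann surface of $\sqrt p$. By Poisson summation, $\theta>0$ on $\R^g$. If $g=0$, then $\theta=1$. Put
\begin{equation}\label{cN}
\cN(s)=\frac{C_{\rm W}^{g+1}s^{-(g+1)/4}}{\theta(0)}\prod_{j<k}|(a_j-a_k)(b_j-b_k)|^{1/4}\prod_{v\in\pa\Si}|q(v)|^{-1/8}.
\end{equation}

The parameters $\al,\bt$ enter through an electrostatic problem. Let $m=\bt$ in cases I and II, and let $m\in\Z$ in case III. Let $\psi(z)=r(z)/(z\sqrt{p(z)})$, where the polynomial $r$ is determined by the linear conditions
\[
\psi(z)=is+\frac\bt z+O(z^{-2}),\qquad \int_{\Si_j}\psi_+dx=0\ \ (1\le j\le g),\qquad
r(0)=\begin{cases}-\al\sqrt{p}_+(0)&{\rm (I)},\\ 0&{\rm (II)},\\ (\bt-m)\sqrt{p(0)}&{\rm (III)}.\end{cases}
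\]
Set $\mu=\frac i\pi\psi_+$ on $\Si$. In case I this function has a pole at $0$. An integral against $\mu$ then means the limit of the integral over $|x|>\ep$, after a multiple of $\ln\ep$ has been discarded. The density $\mu$ has mass $m$ on $\Si_0$ and mass $0$ on the other intervals. As we check in Section \ref{sec:xi}, there are constants $\lb_j$ such that
\begin{equation}\label{EL}
Q(x)+2\int_\Si\ln|x-t|\,\mu(t)dt=\lb_j\ \text{ on }\Si_j,\qquad Q(x)=2isx-i\pi\al\sgn x+2(\bt-m)\ln|x| .
\end{equation}
Define
\[
\cE_m=\frac12\int_\Si Q\mu\,dx+\frac{m\lb_0}2,\qquad u^{(m)}_j=\frac{\lb_j-\lb_0}{2\pi i},\quad 1\le j\le g .
\]
Then $\cE_m=-\gamma s^2+\cdots$ is a quadratic form, and $u^{(m)}=sV+\cdots$ is a linear form, in $(s,\al,\bt,m)$. Our main result is as follows.

\begin{theorem}\label{main}
As $s\to+\infty$, uniformly for $(\al,\bt)$ in compact sets of admissible parameters,
\begin{equation}\label{result}
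F(s)=\frac{\cN(s)\,(2s)^{\bt^2-\al^2}}{G(1+\al+\bt)G(1+\al-\bt)}\sum_m C_m\,e^{\cE_m}\Big[\theta(u^{(m)})+O(1/s)\Big].
\end{equation}
In cases I and II the sum has the single term $m=\bt$. In case III it has the two terms $m=\lfloor\Re\bt\rfloor$ and $m=\lfloor\Re\bt\rfloor+1$. The coefficients are
\[
C_m=\begin{cases}
G(1+2\al)&{\rm (I)},\\
(2\pi)^\al\,(s^2|c_0|)^{\al^2},\quad c_0=q(0)^2/p'(0)&{\rm (II)},\\
G(1+\al+\bt-m)\,G(1+\al-\bt+m)\,\big(2s\Om'(0)\big)^{\al^2-(\bt-m)^2}&{\rm (III)}.
\end{cases}
\]
\end{theorem}

\begin{remark}
Let $\al,i\bt\in\R$. In case III the term $m=1$ is then absorbed in the error. In all cases the remaining vector $u^{(m)}$ is real, so \eqref{result} gives $\ln F$ up to $O(1/s)$, with no arithmetic condition on $V$. In case I the coefficient of $\ln s$ is $\bt^2-\al^2-(g+1)/4$, as the numerical experiments in \cite{XZZ} suggested. For complex $\bt$, the two terms in case III are of the same order when $\Re\bt\in\frac12+\Z$, as in the Basor--Tracy conjecture for Toeplitz determinants (see \cite{DIK}).
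\end{remark}

\begin{remark}
For $\Si=(a,b)$ with $a<0<b$, a case raised in \cite[Remark 3]{DKV}, we have $\cN=C_{\rm W}(s(b-a)/2)^{-1/4}$ and
\[
\cE_\bt=-\frac{(b-a)^2s^2}8+\big(2\al\sqrt{|ab|}+i\bt(a+b)\big)s-2i\al\bt\arcsin\frac{a+b}{b-a}+\bt^2\ln\frac{b-a}4-\al^2\ln\frac{4|ab|}{b-a}.
\]
For $\Si=(0,1)$, the determinant is a Painlev\'e V $\tau$-function \cite{BD}, and Theorem \ref{main} gives its connection constant:
\[
\det(I-K^{(\al,\bt)})_{L^2(0,s)}=\frac{C_{\rm W}(2\pi)^\al e^{-i\pi\al\bt}}{G(1+\al_+)G(1+\al_-)}\Big(\frac s2\Big)^{\bt^2-1/4}\Big(\frac s8\Big)^{\al^2}e^{-s^2/8+i\bt s}\big(1+O(1/s)\big).
\]
\end{remark}

The case $\al=\bt=0$ is the formula conjectured in \cite{FK}, in a footnote to the remark after Theorem 1 there. We prove it first.

\begin{theorem}\label{sine}
For the sine kernel and every $\Si$,
\[
F(s)=\cN(s)\,e^{-\gamma s^2}\theta(sV)\big(1+O(1/s)\big),\qquad s\to+\infty .
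\]
\end{theorem}

In Section 2 we express the derivatives of $\ln F$ in the endpoints and in $\al,\bt$ through a Riemann--Hilbert problem. In Section 3 we solve this problem asymptotically by the steepest descent method, along the lines of \cite{DIZ,XZZ}. In Section 4 we prove Theorem \ref{sine}. There an identity of Fay shows that the oscillating part of the endpoint derivatives is a gradient up to $O(1/s)$, so no averaging is needed and no small divisors appear. The constant is then found by moving the intervals apart, an idea taken from \cite{FK}. In Sections 5 and 6 we integrate in $\al$ and $\bt$, as was done for Toeplitz determinants in \cite{DIK2}, and obtain Theorem \ref{main}. Formula \eqref{DKV} is used as an input.

\section{Riemann--Hilbert problem and differential identities}
We write $\si_j$ for the Pauli matrices, $e_j$ for the standard basis vectors, and $E_{jk}$ for the matrix units. Let $U$ be Tricomi's function, $c=1+2\al$, and $\kappa_\pm=\Gamma(1+\al_\mp)/\Gamma(\al_\pm)$. Set
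\[
\wh\Phi(z)=\mat{(2iz)^{\al_+}U(\al_+,c,2iz)}{-\kappa_+(-2iz)^{\al_-}U(1+\al_-,c,-2iz)}{-\kappa_-(2iz)^{\al_+}U(1+\al_+,c,2iz)}{(-2iz)^{\al_-}U(\al_-,c,-2iz)}.
\]
By \cite[13.7.3]{DLMF}, in each quadrant and slightly beyond it,
\begin{equation}\label{Phias}
\wh\Phi(z)=I+\frac1{2iz}\mat{\al_+\al_-}{\kappa_+}{-\kappa_-}{-\al_+\al_-}+O(z^{-2}),\qquad z\to\infty .
\end{equation}
For $z\in\C_\pm$ define $\Phi$ by
\begin{equation}\label{Phi}
\Phi(z)L_\pm(z)=\wh\Phi(z)J_\pm e^{\xi^0(z)\si_3},\qquad \xi^0(z)=\mp iz-\al_\pm\ln(\mp2iz),
\end{equation}
where $L_\pm=I\mp w^{-1}E_{21}$, $J_+=I$, and $J_-=E_{21}-E_{12}$. For real $x$ with sign $\epsilon$, the connection formula \cite[13.2.41]{DLMF} reads
\[
\frac{\phi(a,c,2ix)}{\Gamma(c)}=\frac{e^{i\pi\epsilon a}}{\Gamma(c-a)}U(a,c,2ix)+\frac{e^{-i\pi\epsilon(c-a)}}{\Gamma(a)}e^{2ix}U(c-a,c,-2ix).
\]
It gives $w\,(B,A)^T=\wh\Phi\,\big(e^{-iz}(2iz)^{\al_-},\,e^{iz}(-2iz)^{\al_+}\big)^T$. Hence the first column of $\Phi$ is the entire function $(B,A)^T$, and $\Phi_+=\Phi_-(I+wE_{12})$ on $\R\setminus\{0\}$. The second column is analytic in $\C_\pm$ and is $O(|z|^{-\eta})$ at $0$. Here and below, $\eta$ denotes some number in $(1/2,1)$. By Liouville's theorem, $\det\Phi=1$.

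We shall need slightly complex $s$. From now on $\Re s$ is large and $|\Im s|\le\ep_0$, where $\ep_0>0$ is so small that $\theta(sV)$ stays away from zero. All functions are continued analytically in $s$ from $s>0$, with $z$ fixed.

After rescaling, $F=\det(I-K)_{L^2(\Si)}$, where
\[
K(x,y)=\frac{h(y)^Tf(x)}{x-y},\qquad f(x)=w(sx)^{1/2}\Phi(sx)e_1,\qquad h(x)^T=\frac{w(sx)^{1/2}}{2\pi i}e_2^T\Phi(sx)^{-1}.
\]
This operator is trace class \cite[Appendix]{DKV} and analytic in $s,\al,\bt$. Suppose that $F\ne0$. Following \cite{IIKS,DIZ}, set
\[
\wt f=(I-K)^{-1}f,\qquad Y(z)=I+\int_\Si\frac{\wt f(x)h(x)^T}{z-x}dx,\qquad \Psi(z)=Y(z)\Phi(sz).
\]
Then $Y_+=Y_-(I-2\pi ifh^T)$ on $\Si$. Since $\Phi e_1$ and $e_2^T\Phi^{-1}$ are entire, $\Psi$ has the following properties.
\begin{enumerate}
\item[(a)] The first column of $\Psi$ is entire. The second is analytic outside $\R\setminus\Si$.
\item[(b)] $\Psi_+(x)=\Psi_-(x)(I+w(sx)E_{12})$ for $x\in\R\setminus(\overline\Si\cup\{0\})$.
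\item[(c)] $\Psi(z)\Phi(sz)^{-1}=I+O(1/z)$ as $z\to\infty$.
\item[(d)] The second column is $O(|z-v|^{-\eta})$ at each $v\in\pa\Si\cup\{0\}$.
\end{enumerate}
In particular, $\det\Psi=\det Y=1$. Put $\pa_\pm=\frac12(\pa_\al\mp\pa_\bt)$, so that $\pa_\pm\ln w(z)=\ln(\pm2iz)$.

\begin{lemma}\label{lem:di}
If $F\ne0$, then
\begin{equation}\label{di}
\pa_\pm\ln F=-\int_0^{\pm i\infty}\Big[(\Psi^{-1}\Psi')_{11}(z)-s(\Phi^{-1}\Phi')_{11}(sz)\Big]dz .
\end{equation}
If in addition $\al=\bt=0$, then $\Psi'\Psi^{-1}$ is rational, and for $v\in\pa\Si$,
\begin{equation}\label{div}
\pa_v\ln F=\res_{z=v}\tfrac12\tr(\Psi'\Psi^{-1})^2 .
\end{equation}
\end{lemma}

Identity \eqref{div} goes back to \cite{JMMS}. Identity \eqref{di} is of the type studied in \cite{Be}.

\begin{proof}
Let
\begin{equation}\label{cV}
\Pi=\tfrac12\Phi\si_3\Phi^{-1},\qquad \cV=(\pa_\pm\Phi)\Phi^{-1}+\ln(\pm2iz)\,\Pi=\pa_\pm(\Phi w^{\si_3/2})\,(\Phi w^{\si_3/2})^{-1}.
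\end{equation}
The jump of $\Phi w^{\si_3/2}$ on $\R$ does not depend on the parameters. So $\cV$ is analytic off the ray $(0,\pm i\infty)$, where its left value minus its right value is $-2\pi i\Pi$. It is $O(|z|^{-\eta})$ at $0$, and $O(\ln|z|)$ at infinity by \eqref{Phi}. We have $\pa_\pm f=\cV(sx)f$ and $\pa_\pm h^T=-h^T\cV(sx)$. Cauchy's formula now gives
\[
\pa_\pm K(x,y)=h(y)^T\frac{\cV(sx)-\cV(sy)}{x-y}f(x)=-\int_0^{\pm i\infty}\frac{h(y)^T\Pi(sz)f(x)}{(z-x)(z-y)}dz .
\]
The integral converges in trace norm. At infinity this is clear. Near $0$, split the integrand into two kernels of rank one by writing $\si_3=E_{11}-E_{22}$. In each of them one factor is $w^{1/2}O(1)$. The other is $w^{1/2}\,O(|z-\cdot|^{-1}+|z|^{-\eta})$, and its $L^2$ norm is $O(|z|^{-\eta})$ because $\Re\al>-1/2$.

By partial fractions, $(I-K)\frac{\wt f}{z-\cdot}=Y(z)\frac{f}{z-\cdot}$. Therefore
\[
\pa_\pm\ln F=-\tr\big((I-K)^{-1}\pa_\pm K\big)=\int_0^{\pm i\infty}\!\!\int_\Si\frac{h(x)^T\Pi(sz)Y(z)^{-1}\wt f(x)}{(z-x)^2}dxdz=-\int_0^{\pm i\infty}\tr\big(\Pi(sz)Y^{-1}Y'\big)dz,
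\]
which is \eqref{di}.

Let $\al=\bt=0$. Put $\epsilon_v=1$ for $v=b_j$ and $\epsilon_v=-1$ for $v=a_j$. Near $v$ we have $\Psi=\Psi_v(z)\big(I-\frac{\epsilon_v}{2\pi i}\ln(\epsilon_v(v-z))E_{12}\big)$ with $\Psi_v$ analytic. So $\Psi'\Psi^{-1}$ is rational, and the residue in \eqref{div} is $-\frac{\epsilon_v}{2\pi i}(\Psi^{-1}\Psi')_{21}(v)$. This is $-\epsilon_v$ times the resolvent kernel at $(v,v)$, and hence equals $\pa_v\ln F$.
\end{proof}

We shall integrate these identities along paths that start where $F\ne0$. Our estimates bound the derivative of $\ln F$ for as long as $F\ne0$, so $F$ cannot vanish on such a path. For the sine kernel and $s>0$, we have $F>0$.

\section{Asymptotic analysis of $\Psi(z)$}
Denote by $T_m=D_m\theta(u^{(m)})$ the $m$th term of \eqref{result}, with the factor in front of the sum included and the error omitted. The reflection $(\Si,\bt,m)\to(-\Si,-\bt,-m)$ preserves $F$ and $T_m$. We may therefore assume that $a_0=0$ in case II, and that
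\[
\vartheta:=\Re\bt-m\in[0,1/2]
\]
in case III. We write $u=u^{(m)}$ and $u_0=0$. In cases I and II, the derivatives $\pa_\pm$ also act on $m=\bt$.

\subsection{The exponent}\label{sec:xi}
The polynomial $q$ has one zero in each $\Si_j$. So $\Om$ is real and $\Om'>0$ on $\R\setminus\overline\Si$, and $\Im\Om_+\ge0$ on $\Si$. By the maximum principle,
\begin{equation}\label{ImOm}
\pm\Im\Om(z)\ge|\Im z|,\qquad z\in\C_\pm .
\end{equation}
The conditions on $r$ give $\psi(z)=is+\frac{\bt-m}z+\int_\Si\frac{\mu(t)dt}{z-t}$. For $z\in\C_\pm$ set
\[
\xi(z)=\mp isz-\big(\al\pm(\bt-m)\big)\ln(\mp2isz)\mp\int_\Si\ln\big(\mp2is(z-t)\big)\mu(t)dt .
\]
Then $\xi'=-\al/z\mp\psi$, and $\xi(z)=\xi^0(sz)+O(1/z)$ at infinity. On $\Si$, the left-hand side of \eqref{EL} equals $\xi_--\xi_+-2\bt\ln2s$, and its derivative is $\psi_++\psi_-=0$. In case I, $\xi'$ has no pole at $0$, by the choice of $r(0)$. This proves \eqref{EL}. With $d=\lb_0/2+\bt\ln2s$, we obtain
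\begin{align}
\xi_--\xi_+&=2d+2\pi iu_j\quad\text{on }\Si_j,\label{xidiff}\\
\xi_++\xi_-&=-2\al\ln(2s|x|)+i\pi(\bt-m)\sgn x+i\pi\int_\Si\sgn(x-t)\mu(t)dt\quad\text{on }\R\setminus\{0\}.\label{xisum}
\end{align}
If $x\notin\overline\Si$, the mass of $\mu$ on the side of $x$ opposite to $0$ is an integer. Hence $e^{\xi_++\xi_-}=1/w(sx)$ there. Note also that
\begin{equation}\label{xis}
\xi\pm d=\mp is\Om-\al\ln s+(\text{a function independent of }s).
\end{equation}

In case III, a subscript $m$ on $\Phi,\wh\Phi,\xi^0,w,\Pi,\cV$ means that $\bt$ is replaced by $\bt-m$. The new parameters are admissible, since $\Re(\al\pm(\bt-m))>-1$.

\begin{lemma}\label{lem:en}
We have $\pa_\pm u=\pm\int_0^{\pm i\infty}\om\,dz$, where $\om_j(z)=\frac1{2\pi i}\int_\Si\frac{\mu_j(t)dt}{z-t}$. Let $\Upsilon=\cE_m+(\bt^2-\al^2)\ln2s$. Then, as $z\to0$ in $\C_\pm$,
\begin{align*}
{\rm (I)}&\quad \xi(z)\to\pa_\pm\Upsilon,\qquad\qquad {\rm (II)}\quad \xi(z)+\al\ln z\to\pa_\pm\Upsilon,\\
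{\rm (III)}&\quad \xi(z)-\xi^0_m\big(s\Om(z)-s\Om(0)\big)\to\pa_\pm\big[\Upsilon+(\al^2-(\bt-m)^2)\ln(2s\Om'(0))\big].
\end{align*}
\end{lemma}

\begin{proof}
The logarithmic potential of $\mu_j$ is constant on each interval. Integrating \eqref{EL} against $\mu_j$ therefore gives
\begin{equation}\label{uj}
2\pi iu_j=\int_\Si\big(Q(t)+2m\ln|b_0-t|\big)\mu_j(t)dt .
\end{equation}
In cases I and II we may replace $b_0$ by $0$. In all cases, then, $2\pi i\,\pa_\pm u_j=\int(\mp\ln|t|-\frac{i\pi}2\sgn t)\mu_jdt$. This is the first assertion.

Take a second set of values of $(s,\al,\bt,m)$, and mark its data by a star. Integrating each equation \eqref{EL} against the other density gives
\[
\int Q^*\mu+\lb_0m^*=\int Q\mu^*+\lb_0^*m .
\]
In case I, by bilinearity, it suffices to check this for $\al^*=0$. Only one density then has a pole, and the order of integration can be changed. Thus $\cE_m$ is half the quadratic form of this symmetric bilinear form, and its variation is
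\begin{equation}\label{dE}
\delta\cE_m=\int_\Si\mu\,\delta Q\,dx+\lb_0\,\delta m .
\end{equation}
So $\pa_\al\cE_m=-i\pi\int\mu\sgn t\,dt$. Also $\pa_\bt\cE_m=\lb_0$ in cases I and II, and $\pa_\bt\cE_m=2\int\mu\ln|t|\,dt$ in case III. Since $\pa_++\pa_-=\pa_\al$ and $\pa_--\pa_+=\pa_\bt$, the limits (I) and (II) follow from \eqref{xidiff} and \eqref{xisum} as $x\downarrow0$. In case III the limit is
\begin{equation}\label{lim3}
\big(\al\pm(\bt-m)\big)\ln\Om'(0)\mp\int_\Si\ln(\pm2ist)\mu(t)dt ,
\end{equation}
which agrees with the stated derivative.
\end{proof}

\subsection{Outside parametrix}
Let $\chi(z)=\prod_j\big(\frac{z-b_j}{z-a_j}\big)^{1/4}$, with $\chi(\infty)=1$, and let $\cA(z)=\int_{b_0}^z\om$. On $\Si_j$ we have $\chi_+=i\chi_-$ and $\cA_++\cA_-\equiv\tau e_j$ modulo $\Z^g$, where $e_0=0$. Subscripts on $\theta$ and $\ln\theta$ denote partial derivatives.

We use two classical identities \cite[p.~13 and Corollary 2.12]{Fay}. Let $\mathsf E$ be the prime form and $\mathsf W$ the normalized bidifferential, written in the coordinate $z$, so that $\mathsf E\sim z-y$ and $\mathsf W\sim(z-y)^{-2}$. With $\Delta=\cA(z)-\cA(y)$,
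\begin{gather}
\frac{\theta(\Delta)}{\theta(0)\mathsf E(z,y)}=\frac1{2(z-y)}\Big(\frac{\chi(z)}{\chi(y)}+\frac{\chi(y)}{\chi(z)}\Big),\label{szego}\\
\frac{\theta(u+\Delta)\theta(u-\Delta)}{\theta(u)^2\mathsf E(z,y)^2}=\mathsf W(z,y)+\sum_{j,k}(\ln\theta)_{jk}(u)\,\om_j(z)\om_k(y).\label{fay}
\end{gather}
Both continue to the second sheet, where $\chi^2$ and $\cA$ change sign.

If $\theta(u)\ne0$, there is a matrix $M$, analytic outside $\overline\Si$, with $\det M=1$, such that
\[
M_+=M_-J_-e^{2\pi iu_j\si_3}\ \text{ on }\Si_j,\qquad M(\infty)=I,\qquad M=O(|z-v|^{-1/4})\ \text{ at }v\in\pa\Si .
\]
It is given by (cf.\ \cite{DIZ,KK,Ko})
\begin{equation}\label{M}
\big(M(y)^{-1}M(z)\big)_{kl}=\Big[\Big(\frac{\chi(z)}{\chi(y)}\Big)^{-\si_2}\Big]_{kl}\frac{\theta(0)\,\theta(u-\Delta_{kl})}{\theta(u)\,\theta(\Delta_{kl})},\qquad \Delta_{kl}=(-1)^k\cA(y)-(-1)^l\cA(z).
\end{equation}
Indeed, the right-hand side has the required jumps by quasi-periodicity, has no poles by \eqref{szego}, and equals $I$ at $z=y$. The bounds on $M$ are uniform when $\Im u$ is bounded and $|\theta(u)|$ is bounded below. Expanding \eqref{M} and its trace at $z=y$, we obtain
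\begin{gather}
(M^{-1}M')_{11}=-\om\cdot\nabla\ln\theta(u),\qquad (M^{-1}M')_{21}=-i\frac{\chi'}\chi\,\frac{\theta(0)\theta(u-2\cA)}{\theta(u)\theta(2\cA)},\label{M1}\\
\tfrac12\tr(M^{-1}M')^2=\Big(\frac{\chi'}\chi\Big)^2+\sum_{j,k}\Big(\frac{\theta_{jk}(u)}{\theta(u)}-\frac{\theta_{jk}(0)}{\theta(0)}\Big)\om_j\om_k .\label{M2}
\end{gather}
Let $\Lambda=M\si_3M^{-1}$. If $X$ is the matrix \eqref{M}, then $\tr\Lambda(z)\Lambda(y)=4X_{11}X_{22}-2$. By \eqref{szego} and \eqref{fay},
\begin{equation}\label{M3}
\frac{\tr\Lambda(z)\Lambda(y)}{(z-y)^2}=2\mathsf B(z,y)+4\sum_{j,k}(\ln\theta)_{jk}(u)\,\om_j(z)\om_k(y),\qquad \mathsf B=2\mathsf W-\frac1{(z-y)^2}.
\end{equation}

The outside parametrix is
\[
N(z)=M(z)J_\pm e^{(\xi(z)\pm d)\si_3},\qquad z\in\C_\pm .
\]
By \eqref{xidiff} it has no jump on $\Si$. On $\R\setminus\overline\Si$ its jump is $wE_{12}-w^{-1}E_{21}$, where $w=w(sx)$. We compare it with the function
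\[
S(z)=e^{d\si_3}\Psi(z)L_\pm(sz)\ \text{ if }\Re z\notin\overline\Si,\qquad S(z)=e^{d\si_3}\Psi(z)\ \text{ if }\Re z\in\Si .
\]
On $\R$, the functions $S$ and $N$ have the same jumps, and $SN^{-1}\to I$ at infinity. In addition, $S$ has lower triangular jumps on the vertical lines through $\pa\Si$ and, in case III, on the imaginary axis.

\subsection{Local parametrices}
We use discs of a small fixed radius $\delta$. As in \cite{KMVV}, let
\[
\cB(\ze)=\mat{I_\nu(\ze)}{\frac i\pi K_\nu(\ze)}{\pi i\ze I_\nu'(\ze)}{-\ze K_\nu'(\ze)},\qquad
\cB_\infty(\ze)=(\pi\ze)^{-\si_3/2}\,\frac{I+i\si_1}{\sqrt2}\,e^{\ze\si_3}.
\]
At an endpoint $v\ne0$, take $\nu=0$ and $w_v=w(sz)$. At $v=0$ in case II, take $\nu=2\al$ and $w_v=e^{i\pi\bt}(2sz)^{2\al}$. Let $\ze=\mp is(\Om(z)-\Om(v))$ in $\C_\pm$, so that $\ze^2\sim-4s^2c_v(z-v)$. For $v=a_j$ put
\[
P_v=E_v\,\cB(\ze)\,w_v^{-\si_3/2},\qquad E_v=Nw_v^{\si_3/2}\cB_\infty(\ze)^{-1}.
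\]
For $v=b_j$, conjugate $\cB$ and $\cB_\infty$ by $\si_3$ in these formulas. Then $P_v$ satisfies (a), (b), (d) in the disc. The function $E_v$ has no jump and a removable singularity, and $E_vs^{-\si_3/2}$ is bounded by \eqref{xis}. Let $P_v^L$ denote $P_v$ multiplied by the same triangular factors as in the definition of $S$. The expansions of the Bessel functions give, on the boundary of the disc,
\begin{equation}\label{match}
P_v^LN^{-1}=I+\frac1{8\ze}Nw_v^{\si_3/2}e^{-\ze\si_3}\big[-(1+4\nu^2)\si_3+2i\epsilon_v\si_1\big]e^{\ze\si_3}w_v^{-\si_3/2}N^{-1}+O(s^{-2}).
\end{equation}

In case III we also need a parametrix at $0$. There let
\[
\ze=s(\Om(z)-\Om(0)),\qquad \upsilon=w_m(\ze)/w(sz)=(-1)^m(\ze/sz)^{2\al},\qquad N=E\,J_\pm e^{\xi_m^0(\ze)\si_3}\upsilon^{\si_3/2}.
\]
The last equation defines a function $E=M\varrho^{\si_3/2}$, where $\varrho$ is analytic and nonzero in the disc. By \eqref{xis}, $\varrho(z)/\varrho(0)$ does not depend on $s$. By \eqref{lim3},
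\begin{equation}\label{rho}
\varrho(0)=\big(2s\Om'(0)\big)^{2(\bt-m)}\exp\Big(\lb_0-2\int_\Si\mu\ln|t|\,dt\Big),\qquad |\varrho(0)|\asymp|s|^{2\vartheta}.
\end{equation}
After conjugation by $E$, the $12$ entry of \eqref{Phias} is of order $|s|^{2\vartheta-1}$. We move this entry into the outside parametrix by a rational factor, as in \cite{BL}. Let
\[
\kappa=\frac{\Gamma(1+\al_-+m)}{\Gamma(\al_+-m)},\qquad H=I+\frac{\kappa}{2i\ze}E_{12},\qquad \varkappa=\frac\kappa{2is\Om'(0)},\qquad n=(E^{-1}E')_{21}(0).
\]
We show in the Appendix that
\begin{equation}\label{ratio}
-\varkappa n=T_{m+1}/T_m .
\end{equation}
Suppose that $|1-\varkappa n|$ is bounded below, and set
\begin{equation}\label{Z}
Z=\frac{\varkappa}{1-\varkappa n}E(0)E_{12}E(0)^{-1},\qquad \wt E=\Big(I+\frac Zz\Big)EH^{-1},\qquad P=\wt E\,\Phi_m(\ze)\upsilon^{\si_3/2}.
\end{equation}
The coefficients of $z^{-2}$ and $z^{-1}$ in $\wt E$ vanish, so $\wt E$ is analytic and $P$ satisfies (a), (b), (d) in the disc. Since $\vartheta\le1/2$, the matrices $Z$ and $\wt E\varrho(0)^{-\si_3/2}$ are bounded. By \eqref{Phias}, on $|z|=\delta$,
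\[
P^LN^{-1}(I+Z/z)^{-1}=\wt E\,\wh\Phi_m(\ze)H^{-1}\wt E^{-1}=I+O(1/s).
\]
In cases I and II we set $Z=0$.

\subsection{Final transformation}
Let $R=SN^{-1}(I+Z/z)^{-1}$ outside the discs, and $R=e^{d\si_3}\Psi P_v^{-1}(I+Z/z)^{-1}$ in the disc at $v\in\pa\Si$. In case III, let $R=e^{d\si_3}\Psi P^{-1}$ in the disc at $0$. By (a) and (d), $R$ is analytic in the discs. Its jumps on the circles are $I+O(1/s)$. By \eqref{ImOm} and \eqref{xis}, its jumps on the vertical rays outside the discs are $I+O(e^{-|s||\Im z|})$. It has no other jumps, and $R(\infty)=I$. The theory of small norm problems gives
\begin{equation}\label{R}
R-I=O\big(|s|^{-1}(1+|z|)^{-1}\big),\qquad R'=O\big(|s|^{-1}(1+|z|)^{-2}\big).
\end{equation}
These bounds hold up to the contour, because the jumps are analytic. They are locally uniform in $\al,\bt$ and the endpoints, provided that $|\theta(u)|$ and, in case III, $|1-\varkappa n|$ are bounded below.

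\section{Sine kernel. Proof of Theorem \ref{sine}}
In this section $\al=\bt=m=0$, so $u=sV$ and $Z=0$. The origin plays no special role, and no extra disc is needed there.

We use Rauch's variational formulas (see, e.g., \cite{Ko}). For $\varphi=\Om'$ or $\varphi=\om_j$,
\begin{equation}\label{rauch}
\pa_v\varphi(y)=\res_{z=v}\varphi(z)\mathsf B(z,y),
\end{equation}
since both sides have the same principal part at $v$ and zero periods around the intervals. Expanding at $y=\infty$, where $\mathsf B\sim\Om'(z)/y^2$ and $\om_j\sim V_j/(2iy^2)$, and taking periods, we get
\begin{equation}\label{rauch2}
\pa_v\gamma=\res_v\Om'^2=c_v,\qquad \pa_vV_j=2i\res_v\Om'\om_j,\qquad \pa_v\tau_{jk}=4\pi i\res_v\om_j\om_k .
\end{equation}

\subsection{Derivatives in the endpoints}
Outside the discs,
\begin{equation}\label{split}
\tfrac12\tr(\Psi'\Psi^{-1})^2=\tfrac12\tr(N'N^{-1})^2+\tr(R^{-1}R'N'N^{-1})+\tfrac12\tr(R^{-1}R')^2,
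\end{equation}
where $N'N^{-1}=M'M^{-1}-is\Om'\Lambda$. By \eqref{M1}, the first term on the right is
\[
-s^2\Om'^2+2is\Om'\,\om\cdot\nabla\ln\theta(u)+\tfrac12\tr(M^{-1}M')^2 .
\]
The heat equation says that $\pa_v\theta=\frac1{4\pi i}\sum\theta_{jk}\pa_v\tau_{jk}$ at a fixed argument. Together with \eqref{M2} and \eqref{rauch2}, it gives, as in \cite{KK},
\begin{equation}\label{F0}
\res_v\tfrac12\tr(N'N^{-1})^2=\pa_v\ln F_0,\qquad F_0=e^{-\gamma s^2}\frac{\theta(sV)}{\theta(0)}\prod_{v<v'}|v-v'|^{\epsilon_v\epsilon_{v'}/8}.
\end{equation}

For the second term we need the first correction to $R$. Conjugation by $(I+i\si_1)/\sqrt2$ takes $\si_3$ to $\si_2$, and takes $-\si_3-2i\si_1$ to $\si_2-4iE_{21}$. Hence the term of order $1/s$ in \eqref{match} is
\[
\frac{i\Lambda}{8s(\Om-\Om(v))}
\]
plus a function analytic in the disc. The function $\Om'\Lambda$ is rational with simple poles. Let $\Lambda_v$ be its residue at $v$. Since $(\Om-\Om(v))\Om'\to2c_v$ as $z\to v$, we have outside the discs
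\[
R(z)=I+\frac i{16s}\sum_{v'\in\pa\Si}\frac{\Lambda_{v'}}{c_{v'}(z-v')}+O(s^{-2}).
\]
Now integrate \eqref{split} over $|z-v|=2\delta$ and use \eqref{div}:
\[
\pa_v\ln\frac F{F_0}=-\frac1{16}\sum_{v'}\frac1{c_{v'}}\res_{z=v}\res_{y=v'}\Om'(z)\Om'(y)\frac{\tr\Lambda(z)\Lambda(y)}{(z-y)^2}+O(1/s).
\]
Substitute \eqref{M3}. By \eqref{rauch} and the symmetry of $\mathsf B$, the term $2\mathsf B$ contributes $\pa_v\res_{v'}\Om'^2=\pa_vc_{v'}$ to the double residue, also when $v'=v$. By \eqref{rauch2}, the other term contributes $-\sum(\ln\theta)_{jk}(sV)\,\pa_vV_j\,\pa_{v'}V_k$. Therefore
\[
\pa_v\mathcal D=O(1/s),\qquad\text{where}\quad \mathcal D=\ln\frac{F}{\cN e^{-\gamma s^2}\theta(sV)}-\frac1{16s}\sum_{v'}\frac{\pa_{v'}V\cdot\nabla\ln\theta(sV)}{c_{v'}} .
\]
Here we used that, by \eqref{cN},
\begin{equation}\label{NF0}
\cN e^{-\gamma s^2}\theta(sV)=C_{\rm W}^{g+1}s^{-(g+1)/4}F_0\prod_v|c_v|^{-1/16}.
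\end{equation}

Under dilations of $\Si$, the quantities $\tau$, $V$, $c_v$, $\gamma$ are homogeneous of degrees $0,1,1,2$. So $\mathcal D$ depends only on the products $sv$, and $s\pa_s\mathcal D=\sum_vv\,\pa_v\mathcal D=O(1/s)$. It follows that
\begin{equation}\label{Dlim}
\mathcal D=d_g+O(1/s),\qquad \Re s\to+\infty,\quad |\Im s|\le\ep_0 .
\end{equation}
The limit $d_g$ does not depend on $\Si$, because $\pa_v\mathcal D\to0$ locally uniformly and the set of configurations is connected. It remains to show that $d_g=0$.

\subsection{Separation of the intervals}
Let $s$ be real, and take $\Si_j=(jL-1,jL+1)$ with $L$ large. We first check that the analysis of Section 3 is uniform in $L$. We have
\[
\Om'(z)=\prod_j\frac{z-z_j}{\sqrt{(z-jL)^2-1}},\qquad z_j\in\Si_j .
\]
Near $\Si_j$, all factors but the $j$th are $1+O(1/L)$, so $z_j=jL+O(1/L)$. The one-interval solution
\[
M_j=e^{-i\pi u_j\si_3}\Big(\frac{z-b_j}{z-a_j}\Big)^{-\si_2/4}e^{i\pi u_j\si_3}
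\]
is $I+O(1/L)$ on $|z-jL|=L/3$. A small norm argument then shows that $M=(I+O(1/L))M_j$ inside this circle, and $M=I+O((L+|z|)^{-1})$ outside all such circles, uniformly in $u\in\R^g$. Together with \eqref{ImOm}, this shows that the estimates for the jumps of $R$ hold uniformly for $L\ge L_0$ and $s\ge s_0$.

On the lines $\Re z=(j\pm\frac12)L$, put $\rho=L+|\Im z|$. The Cauchy integral representation of $R$ gives $R-I=O(1/(s\rho))$ and $R'=O(1/(s\rho^2))$ there. Also $N'N^{-1}=-is\si_3+O(s/\rho)$. The last two terms of \eqref{split} thus add up to
\[
-is(\tr R\si_3)'+O(\rho^{-3}).
\]
Their sum is a rational function which is $O(z^{-2})$ at infinity. Its residues at $a_j$ and $b_j$ can therefore be summed by integrating over the two lines, and the total derivative integrates to zero. Since $\pa_L=\sum_jj(\pa_{a_j}+\pa_{b_j})$, we obtain
\begin{equation}\label{dL}
\pa_L\ln(F/F_0)=O(L^{-2})\qquad\text{uniformly for }s\ge s_0 .
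\end{equation}

Now let $L\to\infty$ with $s$ fixed. The kernel between different intervals tends to zero uniformly. By the Fredholm series, $F$ tends to the $(g+1)$th power of the determinant for $(-1,1)$. Next, $|c_v|\to1/2$ and $\gamma=\frac1\pi\int_\Si\Im\Om_+dx\to(g+1)/2$.

To treat $\theta$, let $\mathcal U$ be the logarithmic potential of $\sum k_j\mu_j$. For $j\ge1$ it has flux $2\pi k_j$ through the annulus $1<|z-jL|<L/2$. By the Cauchy--Schwarz inequality,
\[
\pi\,k\cdot(\Im\tau)k=\frac1{2\pi}\int_\C|\nabla\mathcal U|^2\ge|k|^2\ln(L/2).
\]
Hence $\theta\to1$ uniformly on $\R^g$, and $F_0\to(2^{-1/8}e^{-s^2/2})^{g+1}$.

Integrate \eqref{dL} from $L$ to $\infty$, and use \eqref{DKV} with $\al=\bt=0$. This gives
\[
\ln(F/F_0)=(g+1)\ln\big(2^{1/8}C_{\rm W}s^{-1/4}\big)+O(1/s)+O(1/L).
\]
Compare with \eqref{NF0} and \eqref{Dlim}, letting first $s\to\infty$ and then $L\to\infty$. We get $d_g=0$. This proves Theorem \ref{sine}, and in fact proves it for $|\Im s|\le\ep_0$. \qed

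\section{Asymptotic form of the differential identity (\ref{di})}

\begin{proposition}\label{prop}
Let $(\al,\bt)$ range over a compact set of admissible parameters. Suppose that $F\ne0$ and that $|\theta(u^{(m)})|$ is bounded below. In cases I and II,
\[
\pa_\pm\ln F=\pa_\pm\ln T_\bt+O(1/s).
\]
In case III, suppose also that $\vartheta=\Re\bt-m\in[0,1/2]$ and that $|1+T_{m+1}/T_m|$ is bounded below. Then
\[
\pa_\pm\ln F=\pa_\pm\ln(T_m+T_{m+1})+O(\ep_s),\qquad \ep_s=\frac{1+(|s|^{-2|\vartheta|}+|s|^{2|\vartheta|-1})\ln|s|}{|s|}.
\]
For $\vartheta\in[-1/2,0]$ the same holds with $T_{m-1}$ in place of $T_{m+1}$.
\end{proposition}

\begin{proof}
The last sentence follows by reflection. By \eqref{Phias} and \eqref{Phi}, there are constants $k_\pm=k_\pm(\al,\bt)$ such that
\begin{equation}\label{k}
\int_0^z(\Phi^{-1}\Phi')_{11}=\xi^0(z)+k_\pm+O(1/z),\qquad z\to\pm i\infty .
\end{equation}
Let $W=(\Psi^{-1}\Psi')_{11}-(N^{-1}N')_{11}$. By \eqref{M1}, $(N^{-1}N')_{11}=\xi'\mp\om\cdot\nabla\ln\theta(u)$. So \eqref{di} and Lemma \ref{lem:en} give the exact formula
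\begin{equation}\label{exact}
\pa_\pm\ln F=k_\pm+\pa_\pm\ln\theta(u)+\lim_{z\to\pm i0}\Big(\xi(z)-\int_z^{\pm i\infty}W\Big).
\end{equation}
On the imaginary axis outside the discs, the triangular factors in $S$ contribute an exponentially small amount. There, by \eqref{R},
\begin{equation}\label{Wout}
W=-z^{-2}\tr(Z\Pi_N)+O\big(|s|^{-1}(1+|z|)^{-2}\big),\qquad \Pi_N=\tfrac12N\si_3N^{-1}.
\end{equation}

{\it Case I.} The imaginary axis meets no disc and $Z=0$. Hence
\[
\pa_\pm\ln F=k_\pm+\pa_\pm\big(\Upsilon+\ln\theta(u)\big)+O(1/s).
\]
To find $k_\pm$, take $\Si=(-1,1)$. Then
\[
\mu=\frac{isx+\bt-i\al/x}{\pi\sqrt{1-x^2}},\qquad \cE_\bt=-\frac{s^2}2+2\al s-(\al^2+\bt^2)\ln2 .
\]
Formula \eqref{DKV} is locally uniform, so it may be differentiated in $\al$ and $\bt$. Comparing the two results gives
\begin{equation}\label{kval}
k_\pm=\pa_\pm\ln\frac{G(1+2\al)}{G(1+\al_+)G(1+\al_-)} .
\end{equation}
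This completes case I.

{\it Case II.} Let $E=E_v$ with $v=0$. Put $\Pi_\cB=\frac12\cB\si_3\cB^{-1}$, and define $\Pi_\infty$ in the same way from $\cB_\infty$. On $(0,\pm i\delta)$,
\[
W=\ze'\big[(\cB^{-1}\cB')_{11}(\ze)-1\big]+\tr\big(E^{-1}E'(\Pi_\cB-\Pi_\infty)\big)+\tr\big(E^{-1}R^{-1}R'E\,\Pi_\cB\big).
\]
On this segment $\arg\ze$ is close to $\pm\pi/4$, and $|dz|\asymp|s|^{-2}|\ze\,d\ze|$. For $|\ze|\le1$, both $\Pi_\cB$ and $\Pi_\infty$ are $O(|\ze|^{-2\eta})$. For $|\ze|\ge1$,
\[
\Pi_\cB-\Pi_\infty=O\mat{\ze^{-1}}{\ze^{-3}}{1}{\ze^{-1}},
\]
where the $12$ entry is estimated by $I_\nu K_\nu=1/(2\ze)+O(\ze^{-3})$. Since $Es^{-\si_3/2}$ is bounded and analytic, the two traces contribute $O(1/s)$ to $\int W$.

For the first term we use the following formula, proved in the Appendix:
\begin{equation}\label{bes}
\int_\ze^\infty\big[(\cB^{-1}\cB')_{11}-1\big]=-\nu\ln\frac\ze2+\frac d{d\nu}\ln\frac{G(1+\nu)}{(2\pi)^{\nu/2}}+o(1),\qquad \ze\to0 .
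\end{equation}
The integrand is $O(\ze^{-2})$ at infinity. Since $\nu=2\al$ and $\ze^2\sim4s^2|c_0|z$,
\[
-\int_z^{\pm i\infty}W=\al\ln z+\pa_\pm\ln\frac{(2\pi)^\al(s^2|c_0|)^{\al^2}}{G(1+2\al)}+o(1)+O(1/s),\qquad z\to\pm i0 .
\]
Now \eqref{exact}, \eqref{kval} and Lemma \ref{lem:en} give the assertion.

{\it Case III.} On $(0,\pm i\delta)$,
\[
W=\ze'\big[(\Phi_m^{-1}\Phi_m')_{11}-(\xi_m^0)'\big](\ze)+\tr(\wt E^{-1}\wt E'\,\Pi_m)\mp\tfrac12\tr(E^{-1}E'\si_3)+\tr(\wt E^{-1}R^{-1}R'\wt E\,\Pi_m),
\]
where $\Pi_m$ is evaluated at $\ze$. The matrix $\Pi_m$ is $O(|\ze|^{-\eta})$ at $0$ and $\pm\frac12\si_3+O(1/\ze)$ at infinity. So the last term contributes $O(|s|^{-1}+|s|^{2\vartheta-2}\ln|s|)$ to the integral. The first term is integrated by \eqref{k}. With \eqref{exact}, \eqref{Wout}, \eqref{kval} and Lemma \ref{lem:en}, we obtain
\[
\pa_\pm\ln F=\pa_\pm\ln T_m-\mathcal I+O(\ep_s),
\]
where
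\[
\mathcal I=\int_0^{\pm i\delta}\Big[\tr(\wt E^{-1}\wt E'\,\Pi_m)\mp\tfrac12\tr(E^{-1}E'\si_3)\Big]dz-\int_{\pm i\delta}^{\pm i\infty}\frac{\tr(Z\Pi_N)}{z^2}dz .
\]

We turn $\mathcal I$ into an integral over the circle. Let $\ell=\pm\frac12\ln(\pm2i\ze)$ and, by analogy with \eqref{cV}, let $\cV_N=(\pa_\pm N)N^{-1}+\ln(\pm2isz)\Pi_N$. Place all logarithmic cuts along $z\in(0,\pm i\infty)$. The function $\cV_N$ has no other jump, its singularities on $\pa\Si$ are removable, and it is $O(\ln|z|)$ at infinity. The jumps of $\cV_m(\ze)$, $\ell$, $\cV_N$ across the cut are $-2\pi i$ times $\Pi_m$, $\pm\frac12$, $\Pi_N$. By Cauchy's theorem, applied inside and outside the disc,
\[
\mathcal I=\frac1{2\pi i}\oint_{|z|=\delta}\Big[\tr(\wt E^{-1}\wt E'\,\cV_m)-\ell\tr(E^{-1}E'\si_3)+z^{-2}\tr(Z\cV_N)\Big]dz .
\]
On the circle, \eqref{Phi} and the definition of $E$ give
\[
\cV_m=(\pa_\pm\wh\Phi_m)\wh\Phi_m^{-1}+\ell\,\wh\Phi_m\si_3\wh\Phi_m^{-1},\qquad \cV_N=(\pa_\pm E)E^{-1}+\ell\,E\si_3E^{-1}.
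\]
Replace $\wh\Phi_m$ by $H$. By \eqref{Phias}, this changes the first term of $\cV_m$ by $O(1/s)$, and by $O(s^{-2})$ in the $12$ entry. It changes $\wh\Phi_m\si_3\wh\Phi_m^{-1}$ by $O(1/s)$ in the $21$ entry, and by $O(s^{-2})$ in the other entries. In view of \eqref{rho}, $\mathcal I$ changes by $O(\ep_s)$.

By \eqref{Z},
\[
H^{-1}\wt E^{-1}\wt E'H+H^{-1}H'=E^{-1}E'-z^{-2}E^{-1}ZE .
\]
Taking the trace of this identity against $\si_3$ shows that the terms containing $\ell$ now cancel. Its $21$ entry shows that $(\wt E^{-1}\wt E')_{21}(0)=n/(1-\varkappa n)$. The remaining integral is a residue at $0$. Since $((\pa_\pm E)E^{-1})'=E\,\pa_\pm(E^{-1}E')\,E^{-1}$, we find
\[
\mathcal I=\frac{n\,\pa_\pm\varkappa+\varkappa\,\pa_\pm n}{1-\varkappa n}+O(\ep_s)=-\pa_\pm\ln(1-\varkappa n)+O(\ep_s).
\]
By \eqref{ratio}, this is the assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $T$ be the sum of the terms $T_m$ that appear in \eqref{result}. Let $D=D_\bt$ in cases I and II. In case III, let $D=D_m$ for an integer $m$ nearest to $\Re\bt$. Then $D\ne0$, and we must show that
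\begin{equation}\label{goal}
F=T+O(D/s).
\end{equation}
We integrate Proposition \ref{prop} from $(\al,\bt)=(0,0)$. For complex parameters, the path has to avoid the zeros of the $\theta$-functions and of $T$.

The vector $V$ is tangent to the Abel image of the curve at $z=\infty$. A Jacobian $\theta$-function does not vanish identically on any line in such a direction (\cite[Proposition 8.6]{SW}; see also \cite{BV}). That is, for every $u\in\C^g$,
\begin{equation}\label{SW}
t\mapsto\theta(u+tV)\quad\text{is not identically zero}.
\end{equation}

Fix an admissible point $(\al_0,\bt_0)$. By compactness, it suffices to prove \eqref{goal} uniformly near this point along any sequence $s_k\to+\infty$ for which $s_kV$ converges modulo $\Z^g$. Put $s=s_k+t$ with $|t|<\ep_0$. Then $\theta(u^{(m)})$ converges locally uniformly to an analytic function $\Theta_m(\al,\bt,t)$. We restrict $\bt$ to a large disc, so that only finitely many functions $\Theta_m$ occur. Let $\Theta$ be their product. By \eqref{SW}, there is a circle $|t|=\ep<\ep_0$ on which $\Theta(0,0,t)\,\Theta(\al_0,\bt_0,t)\ne0$.

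Fix $t$ on this circle. The admissible points with $\Theta(\al,\bt,t)\ne0$ form the complement of a proper analytic subset of a convex domain, so they form a connected open set. Join $(0,0)$ to $(\al_0,\bt_0)$ in this set by a polygonal path, such that $\Re\bt$ is not constant on any side. For large $k$, all the $|\theta(u^{(m)})|$ are bounded below near the path. This persists under small changes of $t$ and of the final vertex. At the initial vertex, $F/T=1+O(1/s)$ by Section 4. In cases I and II, Proposition \ref{prop} now gives $F/T=1+O(1/s)$ at the final vertex.

In case III, the integral of $\ep_s$ along each side is $O(1/s)$, because $\int_0^{1/2}|s|^{-2\vartheta}\ln|s|\,d\vartheta\le1/2$. By \eqref{rho}, \eqref{ratio} and reflection,
\[
T_{m\pm1}/T_m=O(|s|^{\pm2\vartheta-1}),\qquad |\vartheta|\le1/2 .
\]
So $T$ changes by a factor $1+O(1/s)$ when $\Re\bt$ crosses an integer. Moreover, the last hypothesis of Proposition \ref{prop} can fail only where $\Re\bt=m+\frac12+O(1/\ln|s|)$ for an integer $m$.

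Near such a point the arguments of both $\Gamma$-functions in $\kappa$ have positive real part. Hence $\ln(T_{m+1}/T_m)$ equals $(2\bt-2m-1)\ln s$ plus a function whose real part and derivatives in $\al,\bt$ are bounded. Consider the complex line that contains the side in question. On this line, the set $|1+T_{m+1}/T_m|<1/2$ consists locally of Jordan domains whose perimeters and mutual spacing are of order $1/\ln|s|$. The side meets a bounded number of them. We go around these along their boundaries, which adds $O(1/s)$ to the integral of $\ep_s$. If the final vertex lies in one of the domains, then \eqref{goal} holds on its boundary, and $|D_m|\asymp|D_{m+1}|$ throughout it. The maximum principle for $(F-T)/D_m$ then gives \eqref{goal} inside.

By compactness of the circle, in all three cases \eqref{goal} holds uniformly for $|t|=\ep$ and $(\al,\bt)$ near $(\al_0,\bt_0)$. For fixed $\al,\bt$, the function $(F-T)/D$ is analytic in $|t|\le\ep$. The maximum principle gives \eqref{goal} at $t=0$. \qed

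\section{Appendix}
{\it Proof of \eqref{ratio}.} Mark by a star the data for $s=\al=\bt=0$, $m=1$, so that $Q^*=-2\ln|x|$. By linearity and \eqref{dE},
\[
u^{(m+1)}=u^{(m)}+u^*,\qquad \cE_{m+1}=\cE_m+\lb_0-2\int_\Si\mu\ln|t|\,dt+\cE^* .
\]
By \eqref{uj}, $u^*$ is purely imaginary and $u^*\equiv-2\cA(0)$ modulo $\Z^g$. Also $C_{m+1}/C_m=\kappa\,(2s\Om'(0))^{2(\bt-m)-1}$. On the other hand, $n=\varrho(0)(M^{-1}M')_{21}(0)$. By \eqref{M1} and \eqref{rho}, the identity \eqref{ratio} thus reduces to
\[
e^{\cE^*}=\frac{\chi'(0)}{\chi(0)}\,\frac{\theta(0)}{\theta(2\cA(0))}.
\]
The right-hand side is positive. It equals $\varpi'(0)$, where
\[
\varpi(z)=\frac{\chi(z)^2-\chi(0)^2}{\chi(z)^2+\chi(0)^2}\,\frac{\theta(\cA(z)-\cA(0))}{\theta(\cA(z)+\cA(0))}.
\]
By \eqref{szego}, $\varpi$ is a constant multiple of the ratio of the prime forms based at the two points over $0$. So it is analytic outside $\overline\Si$, including at infinity, and its only zero there is a simple zero at $0$. By real symmetry and quasi-periodicity, on $\Si_j$ we have
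\[
|\varpi_\pm|^2=\varpi_+\varpi_-=e^{-2\pi iu_j^*}=e^{\lb_0^*-\lb_j^*}.
\]
Comparing boundary values with \eqref{EL}, we conclude that
\[
\ln|\varpi(z)|=\ln|z|-\int_\Si\ln|z-t|\,\mu^*(t)dt+\lb_0^*/2 .
\]
Letting $z\to0$ gives $\ln\varpi'(0)=\cE^*$. \qed

\medskip\noindent
{\it Proof of \eqref{bes}.} Bessel's equation gives $(\cB^{-1}\cB')_{11}=\Xi/\ze$, where
\[
\Xi=(\ze^2+\nu^2)I_\nu K_\nu-\ze^2I_\nu'K_\nu',\qquad \Xi'=2\ze I_\nu K_\nu .
\]
We have $\Xi=\ze+O(1/\ze)$ at infinity. Also $\Xi(0)=\nu$, first for $\Re\nu>0$ and then for $\Re\nu>-1$ by analytic continuation. Integration by parts shows that the integral in \eqref{bes} is $-\nu\ln\ze-\mathcal M'(2)+o(1)$, where
\[
\mathcal M(t)=\int_0^\infty x^{t-2}\big(2xI_\nu(x)K_\nu(x)-1\big)dx=\frac{\Gamma(\nu+\frac t2)\Gamma(\frac t2)\Gamma(\frac{1-t}2)}{2\sqrt\pi\,\Gamma(1+\nu-\frac t2)} .
\]
This is the Mellin transform of $2I_\nu K_\nu$ \cite[6.576.5]{GR}, continued past its pole at $t=1$. Hence
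\[
-\mathcal M'(2)=\nu\ln2+\nu\frac{\Gamma'(1+\nu)}{\Gamma(1+\nu)}-\nu-\frac12=\nu\ln2+\frac d{d\nu}\ln\frac{G(1+\nu)}{(2\pi)^{\nu/2}},
\]
which proves \eqref{bes}. \qed

\end{document}
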